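# Rank rigidity for n-dimensional CAT(0) spaces whose group contains Zⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ act geometrically on a proper, geodesically complete CAT(0) space X of dimension n. We prove the Rank Rigidity Conjecture whenever Γ contains Zⁿ: either Γ contains a rank one isometry, or X is a product or a Euclidean building. The dimension is arbitrary, and no smooth or polyhedral structure is assumed. Under the duality condition, we show that a single periodic Morse flat of any dimension suffices.

## 1. Introduction

Throughout, X is an unbounded, proper, geodesically complete CAT(0) space on which a group Γ acts geometrically. A flat is *periodic* if a subgroup of Γ acts cocompactly on it. It is *Morse* if it bounds no flat half-space. A *rank one isometry* is a hyperbolic isometry with a Morse axis.

Genevois and Stocker [GS] proved that Γ contains a rank one isometry if one point of X has a CAT(−1) neighbourhood. They point out that this is a special case of the following conjecture.

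**Rank Rigidity Conjecture** (Ballmann–Buyalo [BBu]). *Either Γ contains a rank one isometry, or X is a nontrivial product, a symmetric space of higher rank, or a Euclidean building of dimension at least two.*

The conjecture is known for:

- Riemannian manifolds (Ballmann [B], Burns–Spatzier [BS]);
- piecewise smooth 2-complexes and piecewise Euclidean 3-complexes (Ballmann–Brin [BB1, BB2]);
- cube complexes (Caprace–Sageev [CS]);
- spaces without 3-flats (Stadler [S3], building on Ricks [Ri]).

For general spaces with higher-dimensional flats, the strongest result I know is Stadler's.

**(S2)** [S2, Main Theorem] *Let k ≥ 2. If every geodesic lies in a k-flat, and X contains a periodic Morse k-flat, then X is a symmetric space, a Euclidean building, or a nontrivial product.*

This theorem assumes flats through every geodesic, all of the same dimension as the periodic flat. We obtain the whole dichotomy without that assumption.

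**Theorem A.** *If dim X = n and Γ contains Zⁿ, then Γ contains a rank one isometry, or X is a nontrivial product or a Euclidean building.*

Two points ξ, η ∈ ∂X are *dual* if γⱼx → ξ and γⱼ⁻¹x → η for some sequence in Γ. The Chen–Eberlein *duality condition* says that the endpoints of every line are dual.

**Theorem B.** *If Γ satisfies the duality condition and X contains a periodic Morse flat, then the Rank Rigidity Conjecture holds for (X, Γ).*

Rank one axes are periodic Morse flats. Symmetric spaces and Euclidean buildings also contain such flats ([Mo, Lemma 8.3], [BB1, Theorem 8.9]). So for irreducible X, under the duality condition, rank rigidity is *equivalent* to the existence of one periodic Morse flat.

**Corollary.**

1. *In Theorem A, suppose n ≥ 2 and one space of directions of X is neither a join nor a spherical building. Then Γ is acylindrically hyperbolic.*
2. *A three-dimensional counterexample to rank rigidity would also violate the flat closing conjecture: X would contain a 3-flat, while Γ would contain no Z³.*

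Part 1 uses the fact, recalled in [GS], that a rank one isometry makes Γ virtually cyclic or acylindrically hyperbolic. Part 2 combines Theorem A with [S3]. We do not prove the conjecture in the absence of a periodic flat.

Both theorems follow from one criterion, whose statement uses another result of Stadler.

**(S1)** [S1, Theorem B] *If F is a periodic Morse flat, there is a finite family ℋ of great hyperspheres in ∂F such that each point of ∂F outside ℋ has a Tits neighbourhood contained in ∂F.*

Call a point of ∂F *regular* if it lies outside some such family. Call a point of a compact Γ-space *almost periodic* if its orbit closure is minimal.

**Theorem C.** *If the boundary of a periodic Morse flat contains a regular almost periodic point, then the Rank Rigidity Conjecture holds for (X, Γ).*

Section 3 produces such a point under the hypothesis of Theorem A. Sections 4–6 prove Theorem C by constructing a new periodic Morse flat, in general of smaller dimension k. If k = 1, it is a rank one axis. If k ≥ 2, we show that every geodesic lies in a k-flat, so (S2) applies.

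## 2. Tools

### 2.1. Conventions and known facts

Our general reference is [BH]. Write |xy| for distance in X and d for the Tits angle on ∂X. The metric d is at most π, is CAT(1), and is lower semicontinuous in the cone topology. Points at distance π are *antipodes*. Unless stated otherwise, topological terms refer to the cone topology. We take limits along subsequences or a fixed ultrafilter.

A line c has endpoints c^± and parallel set P(c). A flat is *along c* if it contains a line parallel to c. We identify a flat with Rⁿ and its boundary with the unit sphere. For a linear subspace U of a flat, P(U) is its parallel set, and P(u) = P(Ru). The map Φ^ξ_T moves each point a distance T towards ξ.

**(P1)** For antipodes a and ζ, the set

Σ(a,ζ) = {ξ : d(a,ξ) + d(ξ,ζ) = π}

is the spherical suspension of its set of directions at a [Ly, Lemma 4.1]. For a line c, we have ∂P(c) = Σ(c⁻,c⁺).

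**(P2)** (π-convergence [PS]) If γⱼ^{±1}x → ξ^± and γⱼζ → ζ′, then d(ζ,ξ⁻) + d(ζ′,ξ⁺) ≤ π.

**(P3)** A round sphere in the Tits boundary bounds a flat or a round hemisphere. A closed convex set whose boundary contains that of a flat contains a parallel flat [L, Proposition 2.1 and Sublemma 2.3].

**(P4)** The centralizer of a hyperbolic g ∈ Γ acts cocompactly on Min(g) [Ru].

**(P5)** If Γ fixes a point of ∂X, then X splits off a line.

For (P5), note that a finite generating set has bounded displacement along a ray to the fixed point. Properness and cocompactness give infinitely many central elements, hence one of infinite order. Its minimal set is convex and Γ-invariant, so equals X by geodesic completeness.

### 2.2. Pulling along a periodic flat

The following is a version of the pulling construction of Guralnik and Swenson [GuS].

**Lemma 2.1.** *Let F be a periodic flat, let Λ < Γ be an abelian group acting cocompactly on F by translations, and let u ∈ ∂F. There are tⱼ ∈ Λ and Tⱼ → ∞ such that tⱼΦ^u_{Tⱼ} → id on P(u). Define p = p_u as lim tⱼΦ^u_{Tⱼ} on X and as lim tⱼ on ∂X. Both maps are 1-Lipschitz, and:*

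*(a) p fixes P(u) and ∂P(u) pointwise, and p(ξ) lies in the closure of Γξ.*

*(b) p(ξ) ∈ ∂P(u) and d(p(ξ),u) = d(ξ,u).*

*(c) If c⁺ = u, then p embeds P(c) isometrically in P(u), compatibly with boundaries.*

*(d) There is r > 0 with the following property. If c⁺ = u and E is a flat along c with p(E) ⊂ F, then p fixes every point of ∂E within r of u.*

*Proof.* Choose sⱼ ∈ Λ and Sⱼ → ∞ so that the isometries sⱼΦ^u_{Sⱼ} of P(u) converge and Sⱼ₊₁ − Sⱼ → ∞. Their successive quotients give tⱼ and Tⱼ. Then (a) is clear.

By (P2), d(ξ,u) + d(pξ,−u) ≤ π. Also d(pξ,u) ≤ d(ξ,u). This gives (b). Since Φ^u_T is an isometry of P(c), (c) follows.

For (d), put φ(x) = |x p(x)| on E. This function is 2-Lipschitz and nonincreasing in direction u. By (a), φ(x) ≤ 2 dist(x,P(u)). We claim that there is T, independent of E, such that

φ(x) ≤ 1 ⟹ φ(x + Tu) ≤ 1/2.

Otherwise there are arbitrarily long segments in direction u on which φ is arbitrarily close to a constant in [1/2,1]. After translation by Λ, they converge to a line in P(u). This contradicts φ ≤ 2 dist(·,P(u)).

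If w is a unit vector of E with |w − u| ≤ 1/(4T), then φ(x) ≤ 1 implies φ(x + Tw) ≤ 1. The set {φ ≤ 1} is nonempty, since the same limiting argument shows that φ tends to zero along each ray in direction u. Thus φ is bounded along a ray in direction w, and p fixes its endpoint. ∎

Two consequences will be used often. First,

(2.1) if a ∈ ∂F is antipodal to ξ, then −a = p_a(ξ) lies in the closure of Γξ.

Second, suppose F is Morse and u is regular. Then ∂P(u) = ∂F by (P1), so p_u retracts ∂X onto ∂F. In particular, each ξ has the antipode −p_u(ξ) in ∂F. By (P2), Γ∂F is dense in ∂X.

### 2.3. Horizontal flats

Fix a minimal closed Γ-invariant set M ⊂ ∂X. An *M-line* is a line c with c⁺ ∈ M. Put

rad(ξ) = sup {d(ξ,ζ) : ζ ∈ M}.

This function is Γ-invariant, lower semicontinuous, and 1-Lipschitz for d. If F is a periodic Morse flat, then

(2.2) rad(u) = π − d(−u, M ∩ ∂F) for u ∈ ∂F.

For regular u this follows by applying p_u. The general case follows by continuity.

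For an M-line c with l = c⁻, put

N(l) = {ξ : rad(ξ) ≤ π − d(ξ,l)}.

A flat E along c is *ρ-horizontal* if every point of ∂E within ρ of l lies in N(l). It is *horizontal* if this holds for some ρ > 0. We record three properties.

**(H1)** Being ρ-horizontal is preserved by Γ, by limits, and by the embeddings in Lemma 2.1(c).

**(H2)** N(l) ⊂ ∂P(c′) for every M-line c′ with c′⁻ = l. This follows from (P1).

**(H3)** The cone over N(l) is convex in the Euclidean cone over (∂X,d). Indeed, it is defined by the inequalities t cos d(ξ,ζ) + t cos d(ξ,l) ≥ 0 for ζ ∈ M, whose left sides are concave functions of tξ.

**Lemma 2.2 (transport).** *Let c be an M-line and R × W ⊂ P(c) a closed convex set. Let ℰ be a family of flats E ⊂ W such that each R × E is ρ-horizontal. Assume that no proper nonempty closed convex subset of W has boundary containing every ∂E.*

*If an M-line c′ with c′⁻ = c⁻ passes through x ∈ R × W, there is an isometric embedding R × W → P(c′) fixing x. It sends the R-lines to parallels of c′ and each R × E to a ρ-horizontal flat.*

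*Proof.* By (H2), the convex set I = (R × W) ∩ P(c′) contains the cone from x over the ρ-ball about c⁻ in each ∂(R × E). Its projection to W is therefore dense. It is also invariant under translation towards c⁻. Extend the identity of I along the lines parallel to c′, and then by continuity. The extension fixes the ρ-balls just mentioned. ∎

**Lemma 2.3 (spreading).** *Let (W,w) be a pointed proper metric space. Let 𝒫 be a family of isometric embeddings f : R × W → X whose endpoints f⁺ = f(+∞,w) form a nonmeagre subset of M. Let 𝒫\* be the closure of the set of their Γ-translates and R-translates. Then there is D such that:*

*(a) For all ζ ∈ M and x ∈ X, some f ∈ 𝒫\* has f⁺ = ζ and |f(0,w) x| ≤ D.*

*(b) If x lies on a line c with c⁺ = ζ, then f(·,w) can be chosen parallel to c.*

*Suppose moreover that, for some x₀ ∈ X and m ∈ M, each ζ ∈ M with ∠_{x₀}(ζ,m) < ε is the endpoint of some f ∈ 𝒫 with f(0,w) = x₀. Then D can be chosen to depend only on ε, X, Γ and M.*

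*Proof.* Fix o ∈ X. The sets {f⁺ : f ∈ 𝒫\*, |f(0,w) o| ≤ j} are closed, so one has interior in M. By minimality, finitely many of its translates cover M. Cocompactness gives (a).

For (b), write x = c(0). Apply (a) at c(−T), translate the parameter by T, and let T → ∞.

For the last statement, move x₀ into a fixed compact set. By compactness and upper semicontinuity of angles, the given set of endpoints then contains one of finitely many fixed nonempty open subsets of M. ∎

### 2.4. Rigid maps

Let Q ⊂ S^{k−1} be closed and convex, with nonempty interior, and contained in an open hemisphere. For k = 1, Q is a point.

A map σ : Q → ∂X is *rigid* if, for **every** x ∈ X, there is an isometric embedding v ↦ x +_σ v of the cone R₊Q with apex x and boundary map σ. The rigid maps on Q form a compact Γ-space. A *σ-flat* is an isometric embedding f : R^k → X whose boundary map ∂f extends σ.

Let u be an interior point of Q and c a line with c⁺ = σ(u). The cones with apex c(−T) are nested and exhaust a flat. So c lies in a unique σ-flat f with c(t) = f(tu). By (P1), parallel lines give parallel flats. Hence

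(2.3) P(c) = P(f) = R^k × Y.

Call σ *saturated* if the following holds for each interior point u. Whenever d(ξ,σ(u)) < π and ξ ∈ ∂P(c) for every line c ending at σ(u), the point ξ lies in the boundary of every σ-flat.

**Lemma 2.4.** *Every almost periodic point of ∂X lies in the image of an almost periodic rigid map whose orbit closure consists of saturated maps.*

*Proof.* The point itself is such a map with k = 1, apart from saturation. Among almost periodic rigid maps whose image contains it, choose σ₀ with k maximal. This is possible because dimensions of flats in X are bounded.

Suppose σ in its orbit closure is not saturated, as witnessed by u and ξ. Then the segment from σ(u) to ξ does not start in σ(Q). By (2.3), through each point of X there is a flat half-space R^k × R₊ whose boundary contains σ(Q) and ξ. Their convex hull gives a rigid extension of σ of one higher dimension.

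Take a minimal set in the orbit closure of this extension. Restriction maps it onto the orbit closure of σ₀. So σ₀ has an almost periodic rigid extension of higher dimension, a contradiction. ∎

Restricting to a small closed ball in the interior of Q, with centre e, does not change the σ-flats. We obtain a minimal set Ω of saturated rigid maps on that ball. Their *centres* σ(e) form a minimal set in ∂X. Every point in the image of a member of Ω is almost periodic.

## 3. Reduction to Theorem C

*Proof of Theorem B from Theorem C.* It suffices to recall why duality makes every ξ ∈ ∂X almost periodic. Suppose γⱼξ → ξ′. Choose lines through a fixed point, from ηⱼ to γⱼξ. Each ηⱼ is dual to ξ. Their limit is dual to ξ and antipodal to ξ′. By (P2), ξ lies in the closure of Γξ′. ∎

For the rest of this section, assume dim X = n and Zⁿ < Γ. The flat torus theorem gives a periodic flat F = Rⁿ, which is Morse for dimension reasons. Let S = ∂F, and fix ℋ as in (S1). We also regard members of ℋ as linear hyperplanes.

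**Proposition 3.1.** *Let M ⊂ ∂X be minimal. Then M ∩ S contains a regular point, or there are m ∈ M ∩ S and a unit vector θ ⊥ m with the following property. For all small s > 0, the point cos(s)m + sin(s)θ is regular and lies in ∂P(c) for every line c with c⁺ = m.*

*Proof of Theorem A from Proposition 3.1 and Theorem C.* Apply the proposition to the centres of a set Ω as in §2.4. In the second alternative, saturation puts the indicated regular points in the image of a member of Ω. In both cases there is a regular almost periodic point, so Theorem C applies. A symmetric space of dimension n containing an n-flat is Euclidean, so that case needs no separate mention. ∎

We now prove Proposition 3.1.

Spaces of directions in X have dimension at most n − 1 [K]. In a finite-dimensional CAT(1) space, each point has an antipode in any top-dimensional round sphere. Moreover, a geodesic reaching that sphere extends inside it to length π [BL, Lemma 2.1]. This gives:

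(3.1) If F₁ is an n-flat, x ∈ F₁, u ∈ ∂F₁ and ζ ∈ ∂X, there is a line through x from some a ∈ ∂F₁ to ζ, with d(a,u) = π − ∠ₓ(ζ,u).

Let Ant be the set of antipodes of points of M. Moving x along a ray to u gives

(3.2) rad(u) = π − d(u, Ant ∩ ∂F₁) for u ∈ ∂F₁.

Among the linear spans of nonempty open subsets of M ∩ S, choose V of least dimension. Choose m\* ∈ M ∩ S and a small ε > 0 so that every nonempty open subset of M ∩ S ∩ B(m\*,10ε) spans V. We may assume that every hyperplane of ℋ meeting this ball contains V. Put B = M ∩ S ∩ B(m\*,ε).

If V = Rⁿ, then m\* is regular. So assume q = n − dim V ≥ 1, and write

P(V) = V × Z, F = V × E₀.

Then dim Z = q. For m ∈ B, horizontality will refer to the line from −m to m. By (2.2), Rm × E₀ is ε-horizontal.

### Step 1. For a comeagre set of m ∈ B, we have P(m) = P(V).

Fix an integer R ≥ 1, and put

𝒴 = {y : dist(y,F) ≤ R and dist(y,P(V)) ≥ 1/R}.

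This set is closed and Λ-cocompact. Let 𝒰 be the closed family of linear subspaces U ⊂ Rⁿ for which P(U) meets 𝒴. We first show that a non-isolated member of 𝒰 is properly contained in another member.

Suppose Uᵢ → U with Uᵢ ≠ U. After translation by Λ, choose yᵢ ∈ P(Uᵢ) ∩ 𝒴 converging to y ∈ P(U). Choose unit vectors eᵢ ∈ Uᵢ ∖ U, and nearest unit vectors eᵢ′ ∈ U. The normalized differences eᵢ − eᵢ′ converge to a unit vector w ⊥ U. For s > 0, put

Tᵢ = s/|eᵢ − eᵢ′|, aᵢ = yᵢ + Tᵢeᵢ, bᵢ = y + Tᵢeᵢ′.

These points lie in 𝒴, and |aᵢbᵢ| ≤ s + |yᵢy|.

Let Π be projection to P(V) followed by projection to F. Projections send flats at bounded distance to parallel flats, so Π(aᵢ) − Π(bᵢ) → sw. Translating by Λ and taking limits gives a, b ∈ P(U) ∩ 𝒴 with

|ab| = s, Π(a) − Π(b) = sw.

Thus projection to P(V) preserves |ab|. By the flat quadrilateral theorem, distance to P(V) is constant on [a,b], so [a,b] ⊂ 𝒴. Letting s → ∞ and recentring gives a line in P(U) ∩ 𝒴 parallel to Rw. Hence U + Rw ∈ 𝒰.

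Now let Bⱼ be the closed set of points of B lying in a member of 𝒰 of dimension at least j. Suppose B₁ has interior, and take j maximal such that Bⱼ has interior. The set Bⱼ ∖ Bⱼ₊₁ is covered by the countably many isolated members of 𝒰. By Baire's theorem, one such U contains an open subset of B. Then V ⊂ U and P(U) ⊂ P(V), a contradiction.

So B₁ is nowhere dense. Taking the union over R proves Step 1.

### Step 2. Horizontal flats near every point of Z.

Let h be the largest integer such that a nonmeagre set of m ∈ B lies in a horizontal h-dimensional subspace of Rⁿ. Then h ≥ q + 1. By Baire's theorem and (H1), there is ρ ∈ (0,ε] such that these subspaces can be chosen ρ-horizontal on a nonempty open subset of B.

By (3.1), (2.1) and Lemma 2.2, all points of some nonempty open subset of M are endpoints of lines in ρ-horizontal h-flats. Lemma 2.3 then gives a constant D with the following property: along any M-line there is a ρ-horizontal h-flat within distance D.

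Call m ∈ B *generic* if P(m) = P(V) and m lies in no horizontal subspace of dimension h + 1. Generic points are comeagre. For generic m, let U_m be the sum of all horizontal subspaces of V containing m. By (H3), U_m × E₀ is horizontal, so dim U_m ≤ h − q. We claim:

(3.3) dim U_m = h − q, and each horizontal h-flat along Rm has the form (v₀ + U_m) × E, where E ⊂ Z is a q-flat.

Let (v,tz) be a direction of such a flat orthogonal to m, written in V × Cone(∂Z). By (3.1), z has an antipode θ ∈ ∂E₀. For small δ > 0, both

−m + δ(v,tz) and −m + δ(0,tθ)

lie in the cone over N(−m). So does their midpoint −m + δv/2. The same holds with −v. Thus the projection of the flat to V lies in a translate of U_m. Its projection to Z is a flat of dimension at most q. Counting dimensions proves (3.3).

Apply this to the lines Rm × {y}, and take limits of generic m. We obtain the following statements for **every** m ∈ B.

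(3.4) Each y ∈ Z is within D of a q-flat E such that Rm × E is ρ-horizontal.

(3.5) There is a subspace U ⊂ V containing m, of dimension h − q, such that U × E₀ is (ρ/2)-horizontal.

For (3.5) we also used (H3).

### Step 3. The flat E₀ in (3.5) can be replaced by any q-flat.

Put ε₁ = ρ/4. Let E ⊂ Z be a q-flat. We claim that every a ∈ Ant ∩ ∂(V × E) with d(a,−m\*) < ε₁ lies in ∂V.

Otherwise write a = cos(s)v + sin(s)z, with v ∈ ∂V, z ∈ ∂E and 0 < s < ε₁. Let ζ ∈ M be antipodal to a. Since d(ζ,v) ≥ π − s, formula (2.2) gives m ∈ B with d(v,−m) ≤ s.

Take points xⱼ = (vⱼ,yⱼ) tending to a along a ray in V × E. Choose γⱼ ∈ Γ with γⱼxⱼ bounded. The spaces γⱼ(V × Z), recentred at xⱼ, converge to a product V × Z_∞ ⊂ X. By (P2), γⱼζ converges to the backward endpoint of the limiting line. So in the boundary of this product there is a point

τ = −cos(s)v + sin(s)z′ ∈ M, with z′ ∈ ∂Z_∞.

By (3.4), Z_∞ contains a q-flat E_∞ such that Rm × E_∞ is ρ-horizontal. Choose θ ∈ ∂E_∞ antipodal to z′, and put u = −cos(ρ)m + sin(ρ)θ. Then

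cos d(τ,u) ≤ −cos²(s) cos ρ − sin(s) sin ρ < −cos ρ,

because 0 < sin s < tan ρ. This contradicts rad(u) ≤ π − ρ and proves the claim.

By (3.2), near −m\* the value of rad on ∂(V × E) therefore depends only on the V-component, and not on E. Put ε₂ = ε₁/4. We conclude:

(3.6) If m ∈ B is within ε₂ of m\*, and U is as in (3.5), then U × E is ε₂-horizontal for every q-flat E ⊂ Z.

### Step 4. A packing argument.

Let H ⊂ Z be the closed convex hull of all q-flats, and put Y = R^{h−q} × H. Parallel flats of top dimension coincide. So by (P3), for each j ≥ 0:

(3.7) No proper nonempty closed convex subset of R^j × H has boundary containing all the spheres ∂(R^j × E).

Let y lie in a q-flat, and put x = (0,y). Suppose ζ ∈ M and ∠ₓ(ζ,m\*) < ε₂. By (3.1), Step 3 and (2.1), there is a line through x from −m to ζ, with m as in (3.6). Lemma 2.2 embeds Y in its parallel set. This embedding takes (0,y) to x and each R^{h−q} × E to an ε₂-horizontal flat.

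The last assertion of Lemma 2.3 spreads these embeddings with a constant **independent of y**. By (3.4), every point of Y is within D of such a base point, after a Euclidean translation. Hence there is D′ with the following property.

(3.8) For each M-line c and each y ∈ Y, there is an isometric embedding f : Y → P(c) with |f(y) c(0)| ≤ D′ that takes every R^{h−q} × E to a horizontal flat along c.

Now let m be generic, let c⁺ = m, and put p = p_m. Consider pf : Y → V × Z. By (3.3), its component in the orthogonal complement of U_m in V is constant on each R^{h−q} × E. This component is affine and Lipschitz. Applying (3.7) to sublevel sets of its coordinates shows that it is constant on Y. Hence pf embeds Y isometrically in a set

(v + U_m) × H,

which is another copy of Y. Here v can be chosen bounded independently of y.

Given R and η > 0, choose y to maximize the cardinality of an η-separated subset of the closed ball B(y,R) ⊂ Y. The maximum is finite because X is proper and cocompact. The image of a maximizing subset is then η-dense in the R-ball about pf(y) in (v + U_m) × H. Also pf(y) is within D′ of p(c(0)).

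Let R → ∞ and η → 0. Since p(P(c)) is closed, it contains an entire set (v + U_m) × H.

Thus there is a flat along c which p maps onto (v + Rm) × E₀ ⊂ F. By Lemma 2.1(d), ∂P(c) contains a ball about m in ∂(Rm × E₀), of radius independent of c. Finally, choose a unit vector θ ∈ V^⊥ outside the hyperplanes of ℋ containing V. This proves Proposition 3.1. ∎

## 4. A flat with compact cross-section

We now prove Theorem C. There is no longer any assumption on dim X. We may assume that X is neither a line nor a nontrivial product.

Let F be the given periodic Morse flat and S = ∂F. Fix ℋ missing the given almost periodic point. Apply Lemma 2.4 to that point, and restrict to a nearby ball. We obtain a minimal set Ω of saturated rigid maps on a ball about e ∈ S^{k−1}. One of them has its image in S ∖ ℋ.

Let M be the set of centres, and let ℱ be the closed set of all σ-flats with σ ∈ Ω. Each f ∈ ℱ has an M-line c_f(t) = f(te), and every M-line arises in this way. Call f *tight* if P(f) = R^k × Y with Y compact.

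### 4.1. The chamber

For σ ∈ Ω, let C(σ) be the set of u ∈ S^{k−1} at which the boundary maps of all σ-flats agree. The cone over C(σ) is closed and convex.

If σⱼ → σ, every σ-flat is a limit of σⱼ-flats: use cones with apex far back on its line. By convexity of distance and minimality of Ω, the set C = C(σ) is independent of σ. It contains no antipodal pair, since otherwise X would be a union of parallel lines.

The set C is polyhedral. To see this, choose σ with image in S ∖ ℋ, and a σ-flat f ⊂ F. For another σ-flat f′, the convex set {∂f′ = ∂f} has nonempty interior. Near any of its points outside ℋ, both boundary maps are isometric maps into S, so they agree. Thus its boundary lies in ℋ. Only finitely many such convex sets exist, and C is their intersection.

It follows that the group G = {w ∈ O(k) : wC = C} is finite.

Suppose σ, σ′ ∈ Ω and σ(u) = σ′(u′) at interior points. By saturation and (P1), σ′ = σw near u′ for some w ∈ O(k). The σ′-flats are then exactly the maps fw, with f a σ-flat. Therefore:

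(4.1) Overlapping members of Ω differ by an element of the finite group G.

### 4.2. Existence of a tight horizontal flat

**Proposition 4.1.** *Some f ∈ ℱ is tight and horizontal.*

*Proof.* Choose m ∈ M ∩ S outside ℋ, and a small ε > 0 such that the 4ε-balls about ±m miss ℋ. Put

O = {ζ ∈ M : d(ζ,−m) > π − ε}.

This is a nonempty open subset of M.

**Lines whose parallel sets have spherical boundary.** For ζ ∈ O, let A_ζ be its set of antipodes in S. If u ∈ B(−m,4ε), then p_u gives

d(u,A_ζ) = π − d(u,ζ).

In particular, A_ζ meets B(−m,ε). For a ∈ A_ζ ∩ B(−m,2ε), let Nor(a) be the set of directions of Σ(a,ζ) at a. A geodesic cannot leave S at a regular point. Hence θ ∈ Nor(a) exactly when

d(exp_a(sθ),A_ζ) = s

for some, equivalently every, s ∈ (0,ε]. So Nor(a) spans a convex cone, and a ↦ Nor(a) has closed graph.

By Baire's theorem, this map has a continuity point a. We claim that Nor(a) is symmetric. Let θ ∈ Nor(a), put u_s = exp_a(−sθ), and let a_s be a nearest point of A_ζ to u_s. Choose θ_s ∈ Nor(a_s) tending to θ as s → 0. The open ε-ball tangent at a_s in direction θ_s misses a. Thus

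⟨−θ, a_s − a⟩ ≤ o(|a_s − a|).

Since |u_s − a_s| ≤ |u_s − a|, it follows that

|a_s − a|² ≤ 2⟨u_s − a, a_s − a⟩ ≤ o(s)|a_s − a|.

So the directions from a_s to u_s converge to −θ. They belong to Nor(a_s), which proves the claim.

Consequently Σ(a,ζ) is a round sphere, possibly consisting of two points. It bounds no hemisphere, since such a hemisphere would lie in Σ(a,ζ). By (P3), it bounds a flat.

Make this choice for every ζ ∈ O. Take a pair (a₀,ζ₀) for which the flat has least dimension ℓ. Let c₀ be a line from a₀ to ζ₀, and put m₀ = −a₀ ∈ M. Let U ⊂ F be the ℓ-dimensional subspace whose boundary agrees with Σ(a₀,ζ₀) near a₀.

**The dimension ℓ equals k.** Let tⱼ and Tⱼ be as in Lemma 2.1 for a₀. Then tⱼ translates F by Tⱼm₀ + o(1), and tⱼζ₀ → m₀.

Fix x ∈ X. By Lemma 2.3(a), there are parametrized ℓ-flats fⱼ with fⱼ(0) within a uniform distance D of x, and with ∂fⱼ(e) = tⱼζ₀. Pass to limits

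f = lim fⱼ, f′ = lim tⱼ⁻¹fⱼ(· + Tⱼe).

The second limit exists and is along c₀, since tⱼ⁻¹x stays at bounded distance from c₀(−Tⱼ). Thus its boundary is Σ(a₀,ζ₀).

By regularity, ∂f maps the ε-ball about e into S. So there are linear isometric embeddings L, L′ : R^ℓ → F with

Le = L′e = m₀, L′(R^ℓ) = U,

and a constant R with the following property. The maps f and L are R-close on a cone about e, while f′ and L′ are R-close on a cone about −e.

Let w ⊥ e be a unit vector and λ > 0. Take T much larger than λ, and then take j large. Consider the two parallel segments

fⱼ([T,Tⱼ−T]e) and fⱼ(λw + [T,Tⱼ−T]e).

Their endpoints are within R + 1 of the corresponding points of F, whose differences are λLw and λL′w. Comparing midpoints gives

λ ≤ λ|Lw + L′w|/2 + 2R + 2.

Letting λ → ∞ gives L = L′.

We have shown that within D of every point there is a flat whose boundary contains the ε-ball about m₀ in ∂U. Apply this at points going backwards along any line c ending at m₀. In the limit, this ball lies in ∂P(c). Saturation gives ℓ ≤ k.

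On the other hand, P(c₀) = R^k × Y by (2.3), and its boundary is an (ℓ−1)-sphere. Hence ℓ = k and Y is compact. So the flat in ℱ through c₀ is tight.

**Horizontality.** For a ∈ A_{ζ₀} near a₀, the convex cone spanned by Nor(a) is close to a linear subspace. It is therefore a linear subspace of the same dimension. The preceding argument applies to (a,ζ₀). Thus the members of Ω centred at −a contain the negative of a disc about a in Σ(a,ζ₀), of a fixed small radius.

Let m′ ∈ M ∩ S be close to m₀, and let a ∈ A_{ζ₀} be nearest to −m′. Then m′ = σ(u) for some σ ∈ Ω centred at −a, with u close to e. By (4.1), u ∈ Ge. Since G is finite, u = e.

So −(M ∩ S) and A_{ζ₀} coincide near a₀. By (2.2), our tight flat is horizontal. ∎

## 5. Closing up the flat

For f ∈ ℱ, define its *pattern*

A(f) = {we : w ∈ O(k), fw ∈ ℱ} ⊂ S^{k−1}.

It depends only on ∂f, and ∂f maps it into M. By (4.1), patterns are uniformly separated, hence finite.

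If fⱼ → f in ℱ, then limits of points of A(fⱼ) lie in A(f). Hence |A(fⱼ)| ≤ |A(f)| for large j.

If moreover f is tight, with cross-section Y, then the fⱼ are eventually tight with uniformly bounded cross-sections. Otherwise, points of P(fⱼ) over fⱼ(0), at distance diam Y + 1 from fⱼ, would converge to such a point of P(f).

**Lemma 5.1.** *Let f ∈ ℱ be tight and horizontal, and put c = c_f. There is R such that every ξ ∈ M sufficiently close to c⁺ is joined to c⁻ by a line c_ξ with |c_ξ(0) c(0)| ≤ R.*

*Proof.* Write P(c) = R^k × Y, and take R > diam Y. It suffices to show that, for ξ near c⁺,

|Φ^ξ_T(c(−T)) c(0)| < R for all T ≥ 0.

Otherwise, by continuity in T, there are ξⱼ → c⁺ and Tⱼ → ∞ for which zⱼ = Φ^{ξⱼ}_{Tⱼ}(c(−Tⱼ)) is at distance exactly R from c(0). The corresponding rays converge to a line parallel to c. So zⱼ converges to a point (v,y) ∈ R^k × Y, where c(0) has first coordinate zero. Since |zⱼ c(−Tⱼ)| = Tⱼ, we have v ⊥ e.

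For u near −e, consider the Busemann function of ∂f(u). Its slope along c is cos d(u,−e). By convexity and horizontality, its slope along any ray towards M is at most this number. Comparing its values at zⱼ and c(0) gives ⟨v,u⟩ ≥ 0.

This holds for all u near −e, and v ⊥ e. So v = 0, contradicting R > diam Y. ∎

As ξ → c⁺, the lines c_ξ accumulate only on parallels of c. Their flats in ℱ are therefore tight for ξ near c⁺. By (H2), they share with f a ball about c⁻ at infinity, so they are horizontal.

By Lemma 2.3, every M-line consequently has a parallel which is a limit of lines of tight horizontal flats. Let N be the least cardinality of a pattern. It follows that some tight horizontal flat has a pattern of size N.

**Proposition 5.2.** *There is a periodic tight flat f₀ ∈ ℱ with |A(f₀)| = N.*

*Proof.* Take a tight horizontal f with |A(f)| = N. Put c = c_f and x = c(0). Choose a compact neighbourhood 𝒩 of c⁺ in M, and R > 0, such that for all ξ ∈ 𝒩:

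- the line c_ξ passes within R of x;
- its flat has a cross-section of diameter at most R and a pattern of size N.

Choose γⱼ ∈ Γ with γⱼc(−j) bounded. By (P2), γⱼx and γⱼc⁺ converge to the same point of M. After left multiplication by a fixed element, this point lies in the interior of 𝒩. Rays from c(−j) to 𝒩 pass uniformly close to x. Hence γⱼ𝒩 ⊂ 𝒩 for large j.

For large j, the element g = γⱼ also has the following property.

(5.1) If σ ∈ Ω has centre in 𝒩 and y ∈ B(x,3R), there is v = je + O(1) such that g⁻¹y +_σ v ∈ B(x,3R).

The implied constant is independent of j, σ and y. Indeed, g⁻¹y stays at bounded distance from c(−j). So along any sequence with j → ∞, the σ-flats through g⁻¹y, recentred at parameter je, subconverge to a flat in ℱ along some c_ξ. That flat passes within 2R of x.

Fix such a j, and take σ₀ with centre in 𝒩. For an integer I, apply (5.1) successively to g^{I−1}σ₀, …, σ₀. This gives a g^Iσ₀-flat passing within 3R of

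x, gx, …, g^I x,

at parameters with successive differences je + O(1). Translate by g^{−⌊I/2⌋}, recentre, and let I → ∞. We obtain fⱼ ∈ ℱ, with centre in 𝒩, which passes in the same manner near gⁱx for every i ∈ Z.

As j → ∞, the fⱼ subconverge to a flat along some c_ξ. So for large j, the flat fⱼ is tight and has a pattern of size N.

The element g is hyperbolic, and its axis is parallel to a line in fⱼ with direction u = e + O(1/j). By (2.3), the parallel set of this axis is R^k × Y with Y compact. Since g fixes ∂fⱼ(u), statement (4.1) shows that its linear part on R^k lies in G. Hence some power of g has minimal set R^k × Y₀, with Y₀ compact and convex.

By (P4), the centralizer of this power acts cocompactly on R^k × Y₀. It preserves the flat over the circumcentre of Y₀. This is the required f₀. ∎

## 6. Reflections, and the end of the proof

Let F₀ be the image of f₀. Being tight, it is Morse. If k = 1, it is a rank one axis and Theorem C is proved. Assume k ≥ 2.

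Identify S₀ = ∂F₀ with S^{k−1}, and put A = A(f₀). Let ℋ₀ be given by (S1). We have

A = M ∩ S₀.

Indeed, if σ ∈ Ω is centred at a point of S₀ and u ∈ S₀ is regular, then p_uσ ∈ Ω has the same centre and has image in S₀.

**Lemma 6.1.** *The vectors in A sum to zero.*

*Proof.* Fix m ∈ A, and parametrize F₀ as a member of ℱ with centre m. It is tight. It is horizontal by (2.2), since A is finite.

By Lemma 5.1, each ξ ∈ M near m is joined to −m by a line. The map p_{−m} sends the boundary of its flat isometrically onto S₀, taking ξ to m and the pattern into A. By minimality of N, it takes the pattern onto A.

By Lemma 2.3, every pattern, pointed at e, therefore contains a congruent copy of (A,m). Apply this to F₀ with each possible centre. It shows that the orthogonal symmetry group of A is transitive on A.

Let β be the sum of A. If β ≠ 0, transitivity gives ⟨β,m⟩ > 0 for every m ∈ A. Then (2.2) gives rad(β/|β|) < π/2. So M has a unique circumcentre, which Γ fixes. This contradicts (P5). ∎

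For m ∈ A, parametrize F₀ as a σ-flat with σ ∈ Ω centred at m. Let C_m ⊂ S₀ be the resulting copy of the chamber C. It contains m in its interior.

**Lemma 6.2.** *Reflection in any facet of C_m preserves A.*

*Proof.* As in §4.1, C_m is the intersection of finitely many convex sets

K_f = {u ∈ S₀ : ∂f(u) = u},

where f is a σ-flat, and these sets have boundary in ℋ₀. So the given facet lies in a facet of some K_f. Choose an interior point b of the given facet lying on only one member of ℋ₀. Let s be the reflection, and put ι = ∂f. Call the side of the mirror not containing m the *outer* side.

The map p_mι is an isometry of S₀ fixing an open set, so it is the identity. Hence A(f) ⊂ A, and equality holds by minimality of N. In particular,

ι(A) ⊂ M.

It also follows that ι(u) ∉ S₀ whenever u ∉ K_f.

Take points u and u′ strictly on the outer side and close to b. The geodesic from u′ to ι(u) must leave S₀. It can do so only at a point v of the mirror near b, and such a point belongs to K_f. Therefore

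(6.1) d(u′,ιu) = d(u′,v) + d(v,u) ≥ d(u′,su).

Now let m′ ∈ A lie strictly on the outer side. Apply (6.1) with u on [b,m′] and u′ on [b,−sm′]. It shows that the concatenation

[−sm′,b] ∪ ι[b,m′]

is a local geodesic. Its length is π, so −sm′ is antipodal to ιm′ ∈ M. By (2.1), sm′ ∈ A.

Thus s maps the outer points of A injectively to inner points of A. By Lemma 6.1, no inner point can be left over. Hence sA = A. ∎

*Proof of Theorem C.* By Lemma 6.2, the mirror image of m in each facet of C_m belongs to A. So C_m contains every point of S₀ for which m is a nearest point of A. The chambers C_m therefore cover S₀.

If u ∈ C_m and x ∈ X, the ray from x to u lies in a σ-flat through x. So every ray ending in ΓS₀ lies in a k-flat. Since ΓS₀ is dense in ∂X, properness implies that every geodesic segment, and then every line, lies in a k-flat.

Finally, F₀ is a periodic Morse k-flat. By (S2), X is a symmetric space, a Euclidean building, or a nontrivial product. In the first two cases it has rank at least k ≥ 2. ∎
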